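\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

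\begin{document}
\title{Counting weight one forms and $2$-dimensional Artin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large sieve inequality for newforms of Galois type in which the level is replaced by its radical. We deduce that $O(R^{6/7+\ve})$ twist classes of exotic weight one forms are unramified outside $R$, and we give two applications. First, we find an asymptotic formula for the number of weight one newforms of level at most $X$. Under Artin's conjecture, the same formula counts all irreducible $2$-dimensional Artin representations of $\Q$ by conductor. Second, we determine the sharp exponents of growth of $\dim S_1(\Gamma_1(N))$ and $\dim S_1(\Gamma(N))$.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{Duk95}, Duke gave the first power-saving bound for the number of cusp forms of weight one and prime level. Wong \cite{Won99} and Michel and Venkatesh \cite{MV02} extended and sharpened it. These results are upper bounds for one nebentypus at a time. They leave open the question of how many weight one newforms there are, which in higher weight is answered by the Riemann--Roch theorem. In this paper we answer it asymptotically.

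\begin{theorem}\label{thm:count}
For $X\ge2$ we have
\begin{equation}\label{eq:main}
\sum_{N\le X}\dim S_1^{\mathrm{new}}(\Gamma_1(N))
=CX^2+O\bigl(X^2e^{-\frac13\sqrt{\log X}}\bigr),
\end{equation}
where
$$
C=\frac{\pi}{2}\sum_K\frac{h_K^2}{w_K^2\,|D_K|^{5/2}\,\zeta_K(2)^2}.
$$
Here $K$ runs over the imaginary quadratic fields, and $D_K$, $h_K$ and $w_K$ are the discriminant, the class number and the number of roots of unity.
\end{theorem}

\begin{theorem}\label{thm:Artin}
The number of irreducible $2$-dimensional Artin representations of $\Q$ of conductor at most $X$ is $X^{2+o(1)}$. If Artin's conjecture holds for even icosahedral representations, then this number is given by the right-hand side of \eqref{eq:main}.
\end{theorem}

We also obtain bounds at each individual level. Recall that a weight one newform, or a $2$-dimensional Artin representation, is \emph{exotic} if the projective image is $A_4$, $S_4$ or $A_5$.

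\begin{theorem}\label{thm:dim}
For every $N\ge1$ we have
$$
\dim S_1(\Gamma_1(N))\ll_\ve N^{1+\ve}
\quad\text{and}\quad
\dim S_1(\Gamma(N))\ll_\ve N^{2+\ve},
$$
and neither exponent can be lowered. The subspaces arising from exotic newforms have dimensions $O_\ve(N^{13/14+\ve})$ and $O_\ve(N^{13/7+\ve})$, respectively.
\end{theorem}

In all three theorems, we control the exotic forms by counting them up to twist.

\begin{theorem}\label{thm:rad}
Let $R$ be squarefree. Up to twist, there are $O_\ve(R^{6/7+\ve})$ modular exotic Artin representations that are unramified at all primes not dividing $R$.
\end{theorem}

\begin{remarks}\
\begin{itemize}
\item The problem of counting Artin representations by conductor was taken up by Rohrlich \cite{Roh13}. He counted the sums of characters, and showed that in dimension $2$ the self-dual representations have density zero. To our knowledge, no asymptotic formula for the irreducible representations has been given in any dimension greater than $1$.

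Our proof shows that almost all weight one newforms have complex multiplication, and that the term of $C$ indexed by $K$ counts those with complex multiplication by $K$. The exotic forms contribute $O(X^{13/7+\ve})$ to \eqref{eq:main}. Forms induced from real quadratic fields are rare because of units; for a fixed field this phenomenon was studied in \cite{Amb14,Zel16}.

\item Michel and Venkatesh \cite{MV02} proved that there are $O(N^{6/7+\ve})$ exotic forms of level $N$ with a given nebentypus. The least level in a twist class can be as large as $R^2$. Their bound therefore gives the exponent $12/7$ in Theorem~\ref{thm:rad}, and the exponent $19/14$ for $\Gamma_1(N)$ when $N$ is the square of a prime. The new point in Theorem~\ref{thm:rad} is that a supercuspidal prime $p$ can be made to cost $p$ instead of $p^2$.

The amplifier that we use is the one in \cite{Duk95,MV02}. For Theorems~\ref{thm:count} and~\ref{thm:Artin}, the bound of \cite{MV02} could replace Theorem~\ref{thm:rad}, once it is combined with the lemmas of \S\ref{sec:prelim}. We do not improve on \cite{MV02} for squarefree level. For prime level the expected number of exotic forms is $O(N^\ve)$, and this is known on average in the octahedral case \cite{BG09}.

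\item The discriminant of a quintic field with Galois group $A_5$ is a square, so it is divisible by the square of every ramified prime. By Tate's lifting theorem \cite[\S6]{Ser77}, such a field comes from an icosahedral representation, which is odd unless the field is totally real. Hence Theorem~\ref{thm:rad} shows that there are $O(X^{13/14+\ve})$ quintic $A_5$-fields of discriminant at most $X$ that are not totally real. Under Artin's conjecture the same bound holds for the totally real ones. The earlier exponents known to us, valid for both signatures, are $399/400$ \cite{ST14} and $39/40$, announced in \cite{BCT}.

\item Proofs of Artin's conjecture have very recently been announced; see \cite[Theorem~1.1]{Liu26} and the references there. They would make the second part of Theorem~\ref{thm:Artin} unconditional. We have not checked these proofs, so we keep the hypothesis explicit. None of our other theorems depends on it.

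The first part of Theorem~\ref{thm:Artin} uses instead the fact that Serre's modularity conjecture has no parity condition in characteristic $2$. Alberts \cite{Alb26} has used Serre's conjecture in a similar way to count number fields.
\end{itemize}
\end{remarks}

The paper is arranged as follows. In \S\ref{sec:prelim} we choose a convenient member of each twist class, and in \S\ref{sec:statement} we state our large sieve inequality, which is proved in \S\ref{sec:sieve}. In \S\ref{sec:amp} we prove Theorem~\ref{thm:rad} and count exotic representations by conductor. In \S\ref{sec:dihedral} we count dihedral representations and finish the proofs of Theorems~\ref{thm:count} and~\ref{thm:Artin}. Theorem~\ref{thm:dim} is proved in \S\ref{sec:dim}.

\subsection{Preliminaries on twist classes of Artin representations}\label{sec:prelim}
Implied constants depend at most on $\ve>0$, whose value may change from line to line. We write $e(x)=e^{2\pi ix}$, and $\tau(n)$ and $\omega(n)$ denote the numbers of divisors and of prime divisors of $n$.

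From now on, an \emph{Artin representation} is a continuous irreducible representation $\rho:G_\Q\to\GL_2(\C)$, up to isomorphism. We write $N(\rho)$ for its conductor, $\PP\rho$ for its projectivization, and $L(s,\rho)=\sum_{n\ge1}\lambda_\rho(n)n^{-s}$. Its restriction to a decomposition group at $p$ is $\rho_p$, with conductor exponent $a(\rho_p)$, and $I_p$ is the inertia group. If $\rho$ is not exotic then it is \emph{dihedral}, i.e.\ induced from a character of a quadratic field.

We call $\rho$ \emph{modular} if there is a cuspidal automorphic representation $\pi$ of $\GL_2$ over $\Q$ that matches $\rho$ at every place under the local Langlands correspondence. All odd $\rho$ are modular, and the odd $\rho$ of conductor $N$ are in bijection with the weight one newforms of level $N$ \cite{DS74,KW09,Kis09}. Tetrahedral and octahedral representations of either parity are modular \cite{Lan80,Tun81}. An even icosahedral representation is modular if it satisfies Artin's conjecture \cite{Boo03}.

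We identify primitive Dirichlet characters with characters of $G_\Q$. The \emph{twist class} of $\rho$ is the set of all $\rho\otimes\psi$. It determines and is determined by $\PP\rho$. Its \emph{radical} is the product of the primes at which $\PP\rho$ ramifies.

The next two lemmas are elementary. Normalizing a twist class one prime at a time is a standard device; see \cite[\S6]{Ser77} for Galois representations and \cite[\S1.1]{BLS20} for twist-minimal Maass forms.

\begin{lemma}\label{lem:twists}
For any $\rho$, any prime $p$ and any integer $j\ge0$, at most $2p^{\lfloor j/2\rfloor}$ characters $\psi$ of $p$-power conductor satisfy $a(\rho_p\otimes\psi)\le j$.
\end{lemma}
\begin{proof}
If $\rho_p=\psi_1\oplus\psi_2$, then one of $\psi_1\psi$ and $\psi_2\psi$ has conductor exponent at most $j/2$, and the bound follows.

Suppose that $\rho_p$ is irreducible. Recall that $a(W)=\int_{-1}^\infty\codim W^{G^u}\,du$, where the $G^u$ are the ramification groups in the upper numbering. These groups are normal, so for $W=\rho_p\otimes\psi$ the integrand is $0$ or $2$. Thus $a(W)\le j$ forces $G^u$ to act trivially on $W$ for $u>j/2-1$. The quotient of two characters $\psi$ with this property is trivial on the same groups, so it has conductor exponent at most $j/2$.
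\end{proof}

\begin{lemma}\label{lem:normal}
There are sets $\mathcal T_p$ of representations of $I_p$, of size bounded independently of $p$, with the following property. Every exotic twist class, of radical $R$ say, has a member $\rho$ of minimal conductor with $\rho|_{I_p}\in\mathcal T_p$ for all $p$. This member is unramified outside $R$, and for each $p\mid R$ with $p\ge7$ one of the following holds:
\begin{enumerate}
\item $\rho|_{I_p}\cong\psi\oplus1$, where $\psi$ is a Dirichlet character modulo $p$, and $a(\rho_p)=1$;
\item $\rho_p$ is irreducible and tame, $\rho|_{I_p}\cong\theta_p\oplus\theta_p^p$ for a character $\theta_p\ne\theta_p^p$ of $\F_{p^2}^\times$, and $a(\rho_p)=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every character of $G_{\Q_p}$ agrees on $I_p$ with a Dirichlet character of $p$-power conductor, and the latter is trivial on the other inertia groups. We may therefore treat the primes separately.

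Suppose that $\rho_p$ is reducible, as it is when $p\nmid R$. After a twist, $\rho|_{I_p}\cong\psi\oplus1$, where $\psi$ has the same order as the cyclic group $\PP\rho(I_p)$. This order is at most $5$, so there are $O(1)$ choices of $\psi$. The character $\psi$ is trivial if $p\nmid R$ and tame if $p\ge7$.

Suppose that $\rho_p$ is irreducible and $p\ge7$. Since $p$ does not divide the order of $\PP\rho(G_\Q)$, wild inertia acts by scalars. As $p$ is odd, we may twist so that $\det\rho_p$ is tame, and then $\rho_p$ is tame. By irreducibility, $\rho|_{I_p}$ is a sum of two distinct characters that are exchanged by Frobenius. This gives (2). The character $\theta_p^{p-1}$ has order at most $5$. It determines $\theta_p$ up to a character factoring through the norm to $\F_p^\times$, that is, up to a twist. So we may take $\theta_p$ from a list of bounded length.

In both cases the exponent obtained for $p\ge7$ is clearly minimal. Finally, for $p\le5$ there are finitely many possibilities for $\PP\rho_p$, because $\Q_p$ has finitely many extensions of degree at most $60$. For each of them we fix a lift of minimal conductor.
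\end{proof}

\begin{definition}
We fix one member of each exotic twist class as in Lemma~\ref{lem:normal}, and call it \emph{normalized}. Its \emph{type} is the collection $(\rho|_{I_p})_p$.
\end{definition}

There are $O(R^\ve)$ types of radical $R$. A type determines the conductor $N$ and the character $\chi=\det\rho$. Let $q$ be the product of the primes $p\ge7$ in case (2). Then
\begin{equation}\label{eq:Mq}
N=Mq^2,\qquad (M,q)=1,\qquad Mq\asymp R,\qquad \chi=\chi_M\chi_q,
\end{equation}
where $\chi_M$ and $\chi_q$ are characters modulo $M$ and $q$. No prime $p\ge7$ divides $M$ more than once, and the part of $M$ supported on $2$, $3$ and $5$ is bounded.

\subsection{The large sieve for a fixed type}\label{sec:statement}
\begin{theorem}\label{thm:sieve}
Let $\mathcal F$ be the set of normalized modular exotic representations of a given type, with conductor $N$ and radical $R$. Let $T\ge1$, and let $(x_n)$ be complex numbers supported on the squares $n\le T$ coprime to $N$. Then
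$$
\sum_{\rho\in\mathcal F}\Bigl|\sum_nx_n\lambda_\rho(n)\Bigr|^2
\ll(RT)^\ve\biggl(R\sum_n|x_n|^2+T^{1/2}\Bigl(\sum_n|x_n|\Bigr)^2\biggr).
$$
\end{theorem}
With $N$ in place of $R$, this is essentially the inequality used in \cite{MV02}. Kuznetsov formulas with prescribed local components have been developed for $\PGL_2$ by Hu \cite{Hu24} and by Hu, Petrow and Young \cite{HPY}. We need weight one and nontrivial central characters, but only an upper bound, so we argue directly from Bessel's inequality.

\section{Proof of the large sieve inequality}\label{sec:sieve}
Throughout this section we fix a type with $\mathcal F\ne\emptyset$ and keep the notation of \eqref{eq:Mq}. Define $k\in\{0,1\}$ by $\chi(-1)=(-1)^k$. Put
$$
\Gamma=\Gamma_0(M),\qquad G=\SL_2(\Z/q\Z),\qquad
U=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \Gamma_\infty=\pm\langle U\rangle.
$$
Reduction modulo $q$ maps $\Gamma$ onto $G$. For $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ and a function $f$ on the upper half-plane $\HH$, set
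$$
(f|\gamma)(z)=\Bigl(\frac{cz+d}{|cz+d|}\Bigr)^{-k}f(\gamma z).
$$

\subsection{Cuspidal representations of finite groups}
For $p\mid q$, let $\sigma_p$ be the cuspidal representation of $\GL_2(\F_p)$ attached to $\theta_p$. It is unitary of dimension $p-1$. We use the following description, given by the Kirillov model \cite[\S13]{PS83}. There is an orthonormal basis of eigenvectors of $U$, one for each eigenvalue $e(u/p)$ with $u\in\F_p^\times$. Diagonal matrices permute this basis up to scalars. Each matrix entry of $\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$ has absolute value
$$
\frac1p\biggl|\sum_{t\in\F_{p^2},\ t^{p+1}=u}\theta_p(t)\,e\Bigl(\frac{\tr t}p\Bigr)\biggr|
$$
for some $u\in\F_p^\times$. The sum is a twisted Kloosterman sum for the algebra $\F_{p^2}$, and by Weil's bound it is at most $2\sqrt p$ in absolute value \cite[\S7]{Del77}. Hence, for any unit eigenvectors $v,v'$ of $U$ and any $c\in\F_p^\times$,
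\begin{equation}\label{eq:bessel}
\bigl|\bigl\langle v,\sigma_p\begin{psmallmatrix}0&-\bar c\\c&0\end{psmallmatrix}v'\bigr\rangle\bigr|\le2p^{-1/2}.
\end{equation}

Let $\Sigma$ be the restriction of $\bigotimes_{p\mid q}\sigma_p$ to $G$. It is self-dual, because the dual of $\sigma_p$ is a twist of $\sigma_p$ by a character of the determinant. The eigenvalues of $U$ on $\Sigma$ are the numbers $e(u/q)$ with $u\in(\Z/q\Z)^\times$, each occurring once. In particular, each eigenvector of $U$ is a pure tensor and lies in a single irreducible constituent of $\Sigma$.

Fix a unit eigenvector $v_1$ with eigenvalue $e(1/q)$, and let $(\sigma,V)$ be the irreducible constituent containing it. Define a unitary representation of $\Gamma$ on $V$ by
$$
\nu(\gamma)=\chi_M(d)\sigma(\gamma).
$$
For each positive integer $t$ coprime to $N$, choose $\gamma_t\in\SL_2(\Z)$ congruent to $\diag(\bar t,t)$ modulo $q$ and to the identity modulo $M$. For $n=t^2$, put
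$$
v_n=\overline{\chi_q(t)}\,\sigma(\gamma_t)v_1.
$$
This is a unit vector with $\sigma(U)v_n=e(n/q)v_n$. All of these objects depend only on the type. When $q=1$ we simply have $V=\C$.

\subsection{Vector-valued forms}
The newform attached to $\rho\in\mathcal F$ is
$$
f_\rho(z)=\sqrt y\sum_{n\ne0}\lambda_\rho(n)\kappa(|n|y)e(nx),\qquad z=x+iy.
$$
If $k=1$, then $\kappa(y)=e^{-2\pi y}$ and $\lambda_\rho(n)=0$ for $n<0$. If $k=0$, then $\kappa(y)=K_0(2\pi y)$ and $\lambda_\rho(-n)=\pm\lambda_\rho(n)$. In both cases $f_\rho|\gamma=\chi(d)f_\rho$ for $\gamma\in\Gamma_0(N)$. Put
$$
g_\rho(z)=\sqrt q\,f_\rho(z/q)=\sum_{u\bmod q}g_{\rho,u}(z),\qquad
g_{\rho,u}(z)=\sqrt y\sum_{n\equiv u\ (q)}\lambda_\rho(n)\kappa\Bigl(\frac{|n|y}q\Bigr)e\Bigl(\frac{nx}q\Bigr).
$$
For scalar forms $g,g'$ on any congruence subgroup, let $(g,g')$ be $\vol(\Gamma\backslash\HH)$ times the mean value of $g\overline{g'}$. For $V$-valued functions satisfying $F|\gamma=\nu(\gamma)F$ for $\gamma\in\Gamma$, let
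$$
(F,F')=\int_{\Gamma\backslash\HH}\langle F(z),F'(z)\rangle\,\frac{dx\,dy}{y^2}.
$$
This is the sum of the scalar inner products of the coordinates in an orthonormal basis of $V$.

\begin{lemma}\label{lem:vector}
There are pairwise orthogonal functions $F_\rho:\HH\to V$, for $\rho\in\mathcal F$, such that
\begin{enumerate}
\item $F_\rho|\gamma=\nu(\gamma)F_\rho$ for $\gamma\in\Gamma$;
\item $\langle F_\rho(z),v_n\rangle=g_{\rho,n}(z)$ for every positive square $n$ coprime to $N$;
\item $(F_\rho,F_\rho)\ll R^{1+\ve}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the subscript $\rho$ where possible. We have $g|\gamma=\chi(d)g$ whenever $Mq\mid c$ and $q\mid b$. Let $\Gamma$ act on functions on the left by $\gamma\cdot w=\chi_M(d)\,w|\gamma^{-1}$. The normal subgroup $\Gamma\cap\Gamma(q)$ fixes $g$, so the translates of $g$ span a unitary representation $W$ of $G$. It contains each $g_u$, since $g_u$ is a linear combination of the functions $g|U^j$.

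Let $\pi$ be the automorphic representation attached to $\rho$. For $p\mid q$, the component $\pi_p$ is supercuspidal of depth zero. Its vectors fixed by $1+p\mathrm M_2(\Z_p)$ form the representation $\sigma_p$ or its dual, according to the normalization of the local correspondence \cite[\S\S19, 34]{BH06}. The component at $p$ of the adelic lift of $g$ is such a vector, because $\chi_q$ is defined modulo $q$. Hence $W$ is isomorphic to a subrepresentation of $\Sigma\cong\Sigma^\vee$.

Now $g_1\ne0$ because $\lambda_\rho(1)=1$, and $U\cdot g_1=e(-1/q)g_1$. So $g_1$ generates the unique irreducible constituent of $\Sigma^\vee$ in which this eigenvalue occurs, namely $V^\vee$. Thus there is a $G$-embedding $\Phi:V^\vee\to W$ that sends $\langle\,\cdot\,,v_1\rangle$ to $g_1$. Define $F$ by $\ell(F(z))=(\Phi\ell)(z)$ for $\ell\in V^\vee$. Property (1) expresses the equivariance of $\Phi$.

Comparing eigenvalues of $U$ in the identity $g|\gamma_t=\chi_q(t)g$ gives $g_{t^2}|\gamma_t=\chi_q(t)g_1$. Therefore
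$$
g_{t^2}=\chi_q(t)\,g_1|\gamma_t^{-1}
=\chi_q(t)\langle\sigma(\gamma_t)^{-1}F,v_1\rangle=\langle F,v_{t^2}\rangle,
$$
which is (2).

Schur's lemma, applied to the invariant form $(\Phi_\rho\ell,\Phi_{\rho'}\ell')$ on $V^\vee$, gives
\begin{equation}\label{eq:schur}
(F_\rho,F_{\rho'})=\dim V\cdot(g_{\rho,1},g_{\rho',1}).
\end{equation}
The function $g_{\rho,1}(qz)$ is a linear combination of twists of $f_\rho$ by characters modulo $q$. Distinct members of $\mathcal F$ lie in distinct twist classes, so their twists have distinct systems of Hecke eigenvalues and are orthogonal. Hence \eqref{eq:schur} vanishes for $\rho\ne\rho'$.

The functions $g_u$ are mutually orthogonal, and $(g_u,g_u)=(g_1,g_1)$ for each of the $2^{-\omega(q)}\varphi(q)$ invertible squares $u$ modulo $q$. Since $\dim V\le\varphi(q)$, it follows from \eqref{eq:schur} that
$$
(F,F)\le2^{\omega(q)}(g,g)=2^{\omega(q)}\,q\,\vol(\Gamma\backslash\HH)\,m_\rho,
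$$
where $m_\rho$ is the mean value of $|f_\rho|^2$. By the Rankin--Selberg method, $m_\rho$ is a constant depending only on $k$ times the residue of $\sum_{n\ge1}|\lambda_\rho(n)|^2n^{-s}$ at $s=1$. This series agrees with $\zeta(s)L(s,\Ad\rho)/\zeta(2s)$ apart from the Euler factors at $p\mid N$, so $m_\rho\ll N^\ve L(1,\Ad\rho)$. The function $L(s,\Ad\rho)$ is entire \cite{GJ78} and has conductor $N^{O(1)}$, so the convexity bound gives $L(1,\Ad\rho)\ll N^\ve$. As $\vol(\Gamma\backslash\HH)\ll M^{1+\ve}$, property (3) follows from \eqref{eq:Mq}.
\end{proof}

\subsection{Poincar\'e series}
For the rest of this section, $m$ and $n$ denote positive squares coprime to $N$. Put
$$
\phi_n(z)=\sqrt{q/n}\;\mathbf 1_{[1,2]}(ny/q)\,e(nx/q)\,v_n,
\qquad
P_n=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\nu(\gamma)^{-1}\phi_n|\gamma.
$$
The operator $\nu(-1)$ is a scalar, and it equals $(-1)^k$ by Lemma~\ref{lem:vector}. So $P_n$ is well defined. It is bounded and compactly supported modulo $\Gamma$. Unfolding and using Lemma~\ref{lem:vector}(2), we find that
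\begin{equation}\label{eq:unfold}
(F_\rho,P_n)=c_k\lambda_\rho(n),\qquad\text{where }c_k=\int_1^2\kappa(t)t^{-3/2}\,dt>0.
\end{equation}

For a positive multiple $c$ of $M$, define
$$
S(m,n;c)=\sum_{d\in(\Z/c\Z)^\times}
\overline{\chi_M(d)}\;e\Bigl(\frac{ma+nd}{qc}\Bigr)\langle v_m,\sigma(\gamma)v_n\rangle,
$$
where $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\Gamma$. The summand is unchanged when $\gamma$ is multiplied by $U$ on either side, so it depends only on $d$ modulo $c$.

\begin{lemma}\label{lem:gram}
We have
$$
\bigl|(P_m,P_n)-\tfrac12\delta_{m=n}\bigr|
\le\sqrt2\sum_{\substack{c\le\sqrt{mn}/q\\M\mid c}}\frac{|S(m,n;c)|}c.
$$
\end{lemma}
\begin{proof}
Unfold $P_n$. The identity coset in $P_m$ contributes nothing unless $m\equiv n\pmod q$, since otherwise $v_m\perp v_n$. The integral over $x$ then forces $m=n$, and the contribution is $\frac12$.

Group the other cosets into double cosets modulo $\Gamma_\infty$, each of which gives an integral over $\HH$. Write $\gamma z=\frac ac-\frac1{c(cz+d)}$ and replace $z$ by $z-d/c$. The double cosets with a given $c>0$ then contribute $S(m,n;c)J$, where
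$$
|J|\le\frac q{\sqrt{mn}}\int_\Omega\frac{dx\,dy}{y^2},\qquad
\Omega=\Bigl\{z\in\HH:\frac qn\le y\le\frac{2q}n,\ |z|^2\le\frac{my}{qc^2}\Bigr\}.
$$
Since $y\le|z|$, the set $\Omega$ is empty unless $c\le\sqrt{mn}/q$. On $\Omega$ we have $|x|\le\sqrt{2m/n}/c$, so its hyperbolic area is at most $\sqrt{2mn}/(qc)$. Hence $|J|\le\sqrt2/c$.
\end{proof}

\subsection{Kloosterman sums}
\begin{lemma}\label{lem:kloosterman}
We have $S(m,n;c)\ll(qc)^\ve\,(m,n,c)^{1/2}\,(c/q)^{1/2}$.
\end{lemma}
\begin{proof}
Write $q=q_1q_2$ with $q_1=(q,c)$, so that $(q_2,q_1c)=1$. We let $d$ run over the invertible classes modulo $q_1c$, which counts each term $q_1$ times. For each class we choose $\gamma$ with
$$
ad\equiv1\pmod{q_1c}\quad\text{and}\quad a\equiv d\equiv0\pmod{q_2}.
$$
Then $\gamma\equiv\diag(\bar d,d)\pmod{q_1}$ and $\gamma\equiv\begin{psmallmatrix}0&-\bar c\\c&0\end{psmallmatrix}\pmod{q_2}$.

Since $v_m$ and $v_n$ are pure tensors, $\langle v_m,\sigma(\gamma)v_n\rangle$ is a product of factors indexed by the primes $p\mid q$. For $p\mid q_2$, the factor is independent of $d$ and is bounded by \eqref{eq:bessel}. For $p\mid q_1$, it is a function $\xi_p(d)$ of $d$ modulo $p$ with $|\xi_p|\le1$. Let $\xi_p$ be the $p$-component of $\overline{\chi_M}$ when $p\mid M$, and let $\xi_p=1$ for all other primes. Then
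\begin{equation}\label{eq:split}
|S(m,n;c)|\le\frac{2^{\omega(q_2)}}{q_1\sqrt{q_2}}\,
\biggl|\sum_{d\in(\Z/q_1c\Z)^\times}e\Bigl(\frac{\bar q_2(m\bar d+nd)}{q_1c}\Bigr)\prod_p\xi_p(d)\biggr|.
\end{equation}
By the Chinese remainder theorem, the last sum is the product over $p^j\,\|\,q_1c$ of sums
$$
S_p=\sum_{d\in(\Z/p^j\Z)^\times}\xi_p(d)\,e\Bigl(\frac{u(m\bar d+nd)}{p^j}\Bigr),
$$
where $u$ is a unit depending on $p$. There are four cases.
\begin{enumerate}
\item If $p\nmid N$, then $S_p$ is a classical Kloosterman sum, and $|S_p|\le(j+1)(m,n,p^j)^{1/2}p^{j/2}$ \cite[Corollary~11.12]{IK04}.
\item If $p\mid N$ and $p\le5$, then $\xi_p$ has bounded modulus dividing $p^j$. Expanding it in additive characters gives $O(1)$ classical Kloosterman sums. As $p\nmid m$, we get $S_p\ll(j+1)p^{j/2}$.
\item If $p\mid N$, $p\ge7$ and $j=1$, then $p\mid M$, because $j\ge2$ for $p\mid q_1$. So $\xi_p$ is a Dirichlet character modulo $p$, and $|S_p|\le2\sqrt p$ by Weil's bound.
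\item If $p\mid N$, $p\ge7$ and $j\ge2$, then $\xi_p$ has period $p$. Averaging over shifts of $d$ by multiples of $p^{\lceil j/2\rceil}$ leaves only the terms with $nd^2\equiv m\pmod{p^{\lfloor j/2\rfloor}}$. These lie in at most two classes modulo $p^{\lfloor j/2\rfloor}$, and $\xi_p$ is constant on each. Each class contributes at most $p^{j/2}$ in absolute value. This is trivial for even $j$, and for odd $j$ the sum over the class reduces to $p^{(j-1)/2}$ times a quadratic Gauss sum modulo $p$. Thus $|S_p|\le2p^{j/2}$.
\end{enumerate}
The sum in \eqref{eq:split} is therefore $O\bigl(\tau(q_1c)(m,n,c)^{1/2}(q_1c)^{1/2}\bigr)$, and the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref*{thm:sieve}}
Let $m,n\le T$. Since $(m,M)=1$, Lemmas~\ref{lem:gram} and~\ref{lem:kloosterman} give
$$
(P_m,P_n)-\tfrac12\delta_{m=n}
\ll\frac{T^\ve}{\sqrt{Mq}}\sum_{r\le T/(Mq)}\frac{(m,r)^{1/2}}{r^{1/2}}
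\ll\frac{T^{1/2+\ve}}{Mq}.
$$
Put $P=\sum_n\overline{x_n}P_n$. By \eqref{eq:unfold} and Bessel's inequality for the orthogonal family $(F_\rho)$,
$$
\sum_{\rho\in\mathcal F}\frac{c_k^2}{(F_\rho,F_\rho)}\Bigl|\sum_nx_n\lambda_\rho(n)\Bigr|^2
\le(P,P)\ll\sum_n|x_n|^2+\frac{T^{1/2+\ve}}{Mq}\Bigl(\sum_n|x_n|\Bigr)^2.
$$
The theorem follows from Lemma~\ref{lem:vector}(3) and $Mq\asymp R$.\hfill$\square$

\section{Amplification}\label{sec:amp}
\subsection{Proof of Theorem~\ref*{thm:rad}}
There are $O(R^\ve)$ types whose radical divides $R$. So it is enough to show that $|\mathcal F|\ll R^{6/7+\ve}$ for $\mathcal F$ as in Theorem~\ref{thm:sieve}. By Hermite's theorem we may assume that $R$ is large.

Let $\ell\nmid N$ be prime, and let $\zeta$ be the ratio of the eigenvalues of $\rho(\mathrm{Frob}_\ell)$. Then $\overline{\chi(\ell)}^{\,j}\lambda_\rho(\ell^{2j})=\sum_{|i|\le j}\zeta^i$. Hence for $r\ge2$,
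\begin{multline}\label{eq:amp}
\overline{\chi(\ell)}^{\,r}\lambda_\rho(\ell^{2r})
-\overline{\chi(\ell)}^{\,r-2}\lambda_\rho(\ell^{2r-4})
-\overline{\chi(\ell)}\lambda_\rho(\ell^2)\\
=\zeta^r+\zeta^{-r}+\zeta^{r-1}+\zeta^{1-r}-\zeta-\zeta^{-1}-1.
\end{multline}
The right-hand side equals $1$ if $\zeta^r=1$ or $\zeta^{r-1}=1$. The order of $\zeta$ is that of an element of $\PP\rho(G_\Q)$. So this condition always holds with $r=4$ if $\rho$ is octahedral, and with $r=6$ if $\rho$ is tetrahedral or icosahedral.

We treat these two parts of $\mathcal F$ separately. Put $L=R^{1/7}$, and let $B\gg L/\log L$ be the number of primes $\ell\le L$ not dividing $N$. Choose $(x_n)$ so that $\sum_nx_n\lambda_\rho(n)$ is the sum of the left-hand side of \eqref{eq:amp} over these primes. Then $\sum|x_n|=\sum|x_n|^2=3B$, and we may take $T=L^{12}$. By Theorem~\ref{thm:sieve}, each part of $\mathcal F$ has size
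$$
\ll R^\ve B^{-2}(RB+L^6B^2)\ll R^{6/7+\ve}.
$$
This proves Theorem~\ref{thm:rad}.\hfill$\square$

\subsection{Summing over twists}
\begin{lemma}\label{lem:class}
An exotic twist class of radical $R$ has $O(XR^{-1+\ve})$ members of conductor at most $X$.
\end{lemma}
\begin{proof}
Let $\rho$ be the normalized member. Every member has the form $\rho\otimes\psi_1\psi_2$, where $\psi_1$ is unramified outside $R$ and $\psi_2$ has conductor $f$ coprime to $R$. Its conductor is $N_1f^2$, where $N_1=N(\rho\otimes\psi_1)$. For a given $\psi_1$, at most $X/N_1$ characters $\psi_2$ satisfy $N_1f^2\le X$. Every prime factor of $R$ divides $N_1$, so Lemma~\ref{lem:twists} gives
$$
\sum_{\psi_1}\frac1{N(\rho\otimes\psi_1)}
\le\prod_{p\mid R}\sum_{j\ge1}2p^{\lfloor j/2\rfloor-j}
=\prod_{p\mid R}\frac4{p-1}\ll R^{-1+\ve}.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:exotic}
There are $O(X^{13/7+\ve})$ modular exotic representations of conductor at most $X$.
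\end{proposition}
\begin{proof}
By Theorem~\ref{thm:rad} and Lemma~\ref{lem:class}, their number is $\ll X\sum_{R\le X}R^{-1/7+\ve}$.
\end{proof}

\subsection{Reduction modulo $2$}
Without modularity we have the following weaker bound.

\begin{proposition}\label{prop:mod2}
There are $O(X^{2+\ve})$ icosahedral representations of conductor at most $X$.
\end{proposition}
\begin{proof}
We use the following case of Serre's conjecture \cite{KW09,Kis09}. A continuous representation $\bar\rho:G_\Q\to\GL_2(\overline{\F}_2)$ with nonsolvable image arises from a newform of weight $2$ or $4$ whose level divides the prime-to-$2$ conductor of $\bar\rho$. By Carayol's lemma \cite[Proposition~3]{Car89}, the nebentypus may be taken to be the lift of $\det\bar\rho$ of odd order.

Fix a place of $\overline\Q$ above $2$. Let $\rho$ be a normalized icosahedral representation of a given type, and let $\bar\rho$ be its reduction. The kernel of reduction on $\PP\rho(G_\Q)\cong A_5$ is a normal $2$-subgroup, hence trivial. So $\bar\rho$ has nonsolvable image and determines the field cut out by $\PP\rho$. Each such field corresponds to two twist classes.

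By the result quoted, $\bar\rho$ arises from an eigenform of weight $2$ or $4$ on $\Gamma_0(N)$ whose nebentypus depends only on the type. These two spaces have dimension $O(N^{1+\ve})$, so there are $O(N^{1+\ve})$ icosahedral classes of the given type. A class has no member of conductor at most $X$ unless $N=Mq^2\le X$. By Lemma~\ref{lem:class} and \eqref{eq:Mq}, the total count is
$$
\ll X^\ve\sum_{Mq^2\le X}Mq^2\cdot\frac X{Mq}
\ll X^{2+\ve}\sum_{q\le\sqrt X}\frac1q\ll X^{2+\ve}.\qedhere
$$
\end{proof}

\section{Dihedral representations}\label{sec:dihedral}
Let $K$ be a quadratic field, and write $D=|D_K|$. If $\psi$ is a character of $G_K$ whose conductor has finite part $\ff$, then $\Ind\psi$ has conductor $D\,\Nm\ff$. Let $\Psi_K(Y)$ be the number of $\psi$ with $\Nm\ff\le Y$.

The narrow ray class group $\mathrm{Cl}_\ff$ has order at most $4h_K\Nm\ff$, and there are at most $\tau(n)$ ideals of norm $n$. Hence
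\begin{equation}\label{eq:trivial}
\Psi_K(Y)\ll h_KY^2\log2Y\qquad(Y\ge1).
\end{equation}
We assume that $X$ is large and put $Z=e^{\sqrt{\log X}}$. Since $h_K\ll D^{1/2}\log D$, it follows that
\begin{equation}\label{eq:tail}
\sum_{K:\,D>Z}\Psi_K(X/D)\ll X^2Z^{-1/2}(\log X)^2.
\end{equation}

\subsection{Real quadratic fields}
\begin{lemma}\label{lem:real}
The sum of $\Psi_K(X/D)$ over all real quadratic fields is $O(X^2Z^{-1/3})$.
\end{lemma}
\begin{proof}
By \eqref{eq:tail} we may suppose that $D\le Z$. Put $Y=X/D\ge\sqrt X$. Let $\eta>1$ be the fundamental unit of $K$, and let $o(\ff)$ be its order modulo $\ff$. Then $|\mathrm{Cl}_\ff|\le4h_K\Nm\ff/o(\ff)$. So the conductors with $o(\ff)>Z$ contribute $O(h_KY^2Z^{-1}\log X)$ to $\Psi_K(Y)$.

The other conductors divide $\alpha=\prod_{j\le Z}(\eta^j-1)$. As $\log\eta\ll Z$, we have $\log|\Nm\alpha|\ll Z^3$. So $\alpha$ has $O(Z^3)$ prime ideal factors. With $\delta=1/\log Z$, this gives
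$$
\sum_{\mathfrak p\mid\alpha}\Nm\mathfrak p^{\delta-1}\le2\sum_{p\le Z^4}p^{\delta-1}\ll\log\log Z.
$$
By Rankin's trick, the number of ideals $\ff\mid\alpha$ of norm at most $Y$ is at most
$$
Y^{1-\delta}\prod_{\mathfrak p\mid\alpha}(1-\Nm\mathfrak p^{\delta-1})^{-1}\le YZ^{-1/2}(\log X)^{O(1)}.
$$
Thus $\Psi_K(Y)\ll h_KY^2Z^{-1/2}(\log X)^{O(1)}$. The lemma follows because $\sum_Kh_KD^{-2}$ converges.
\end{proof}

\subsection{Imaginary quadratic fields}
Now let $K$ be imaginary, and let $\chi_K$ be its quadratic character.

\begin{lemma}\label{lem:imag}
For $Y\ge1$ we have
$$
\Psi_K(Y)=\frac{\pi h_K^2}{w_K^2\sqrt D\,\zeta_K(2)^2}\,Y^2+O(h_KDY^{3/2}).
$$
\end{lemma}
\begin{proof}
Let $\varphi_K$ and $\mu_K$ be the Euler and M\"obius functions on ideals. If $\Nm\ff>4$, the roots of unity are distinct modulo $\ff$, so $|\mathrm{Cl}_\ff|=h_K\varphi_K(\ff)/w_K$. By M\"obius inversion, the number of characters of conductor exactly $\ff$ is
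$$
\frac{h_K}{w_K}(\mu_K*\mu_K*\Nm)(\ff)+O(h_K).
$$
The hyperbola method shows that there are $L(1,\chi_K)y+O(D\sqrt y)$ ideals of norm at most $y$. Hence
$$
\sum_{\Nm\mathfrak a\le y}\Nm\mathfrak a=\tfrac12L(1,\chi_K)y^2+O(Dy^{3/2})\qquad(y>0).
$$
We convolve with $\mu_K*\mu_K$, whose Dirichlet series $\zeta_K(s)^{-2}$ converges absolutely at $s=3/2$, uniformly in $K$. This gives
$$
\Psi_K(Y)=\frac{h_KL(1,\chi_K)}{2w_K\zeta_K(2)^2}Y^2+O(h_KDY^{3/2}).
$$
It remains to insert $L(1,\chi_K)=2\pi h_K/(w_K\sqrt D)$.
\end{proof}

Let $\psi'$ be the conjugate of $\psi$ under the nontrivial automorphism of $K$. We call $\psi$ \emph{special} if $\psi^2=\psi'^2$. If $\psi$ is not special, then $\Ind\psi$ is irreducible and its projective image is dihedral of order at least $6$. That group has a unique cyclic subgroup of index $2$, so $\Ind\psi$ determines $K$ and the pair $\{\psi,\psi'\}$. Moreover $\Ind\psi$ is odd, since complex conjugation does not lie in $G_K$.

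\begin{lemma}\label{lem:special}
Put $n=D\,\Nm\ff$. Then $\mathrm{Cl}_\ff$ has $O(h_Kn^{1/2+\ve})$ special characters.
\end{lemma}
\begin{proof}
If $\psi$ is special, then $\psi^2$ extends to a character $\xi$ of $G_\Q$. The representation $\Ind\psi^2=\xi\oplus\xi\chi_K$ has conductor dividing $n$. So one of the two extensions has a conductor that divides $n$ and is at most $\sqrt n$. This leaves at most $\tau(n)\sqrt n$ choices for $\psi^2$. Each of them has at most $|\mathrm{Cl}_\ff/\mathrm{Cl}_\ff^2|\ll h_K4^{\omega(n)}$ square roots.
\end{proof}

\subsection{Proof of Theorems~\ref*{thm:count} and~\ref*{thm:Artin}}
By \eqref{eq:tail} and Lemma~\ref{lem:real}, there are $O(X^2Z^{-1/3})$ representations of conductor at most $X$ that are induced from a real field or from a field with $D>Z$. These include all the even dihedral ones.

Consider the imaginary fields with $D\le Z$, and note that $Z\ll X^\ve$. By Lemma~\ref{lem:special}, their special characters contribute $O(X^{3/2+\ve})$ in total. On the remaining characters, induction is two-to-one. So by Lemma~\ref{lem:imag} these fields give
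$$
\frac12\sum_{\substack{K\text{ imaginary}\\D\le Z}}\frac{\pi h_K^2}{w_K^2\sqrt D\,\zeta_K(2)^2}\cdot\frac{X^2}{D^2}+O(X^{3/2+\ve})
=CX^2+O(X^2Z^{-1/3})
$$
odd dihedral representations. In the last step we used that the terms of the series for $C$ are $O(D^{-3/2}\log^2D)$.

Odd exotic representations are modular, so Proposition~\ref{prop:exotic} places them in the error term. This proves Theorem~\ref{thm:count}.

The same proposition covers the even tetrahedral and octahedral representations. Under Artin's conjecture it also covers the even icosahedral ones, and otherwise we bound those by Proposition~\ref{prop:mod2}. This proves Theorem~\ref{thm:Artin}.\hfill$\square$

\section{Weight one forms for $\Gamma_1(N)$ and $\Gamma(N)$}\label{sec:dim}
In this section we prove Theorem~\ref{thm:dim}. By the theory of newforms, each odd Artin representation $\rho$ with $N(\rho)\mid N$ contributes $\tau(N/N(\rho))\ll N^\ve$ to $\dim S_1(\Gamma_1(N))$. The number of dihedral ones is at most
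$$
\sum_{K:\,D\mid N}\ \sum_{\Nm\ff\mid N/D}4h_K\Nm\ff\ll N^{1+\ve}.
$$

Let $R$ be the product of the primes dividing $N$. By Theorem~\ref{thm:rad}, the exotic ones lie in $O(R^{6/7+\ve})$ twist classes. Two of them in the same class differ by a character unramified outside $N$. So by Lemma~\ref{lem:twists} their number is
$$
\ll N^\ve\prod_{p^j\|N}p^{6/7+\lfloor j/2\rfloor}\le N^{13/14+\ve},
$$
since $6/7+\lfloor j/2\rfloor\le13j/14$ for all $j\ge1$. This proves both bounds for $\Gamma_1(N)$.

The map $f(z)\mapsto f(Nz)$ gives an isomorphism
\begin{equation}\label{eq:GammaN}
S_1(\Gamma(N))\cong\bigoplus_{\chi\bmod N}S_1(\Gamma_0(N^2),\chi)\subseteq S_1(\Gamma_1(N^2)),
\end{equation}
and the bounds for $\Gamma(N)$ follow.

Finally, take $N=4m$ and $K=\Q(i)$. The ray class group of $K$ modulo $m$ has at least $\varphi(m)^2/4$ characters. By Lemma~\ref{lem:special}, only $O(m^{1+\ve})$ of them are special. Each of the others induces an odd Artin representation whose conductor divides $4m^2$ and whose determinant is defined modulo $4m$. The corresponding newforms lie in the middle space of \eqref{eq:GammaN}. Therefore
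$$
\dim S_1(\Gamma_1(N^2))\ge\dim S_1(\Gamma(N))\gg N^{2-\ve}
$$
for all large $N$ divisible by $4$, so neither exponent can be lowered.\hfill$\square$

\end{document}
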